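\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\PGSO}{\mathrm{PGSO}}

\title{Ikeda type lifts of higher rank to the exceptional groups $E_7$ and $E_8$}
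\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lift cohomological cusp forms of level one and symplectic type on $\GL_6$ to holomorphic cusp forms on the exceptional tube domain. We also lift cusp forms of level one and type $G_2$ on $\GL_7$ to cusp forms on quaternionic $E_8$ and to automorphic forms on compact $E_8$. Only explicit conditions on the weights are assumed. The lifts realize the non-endoscopic Arthur parameters attached to $\Sp_6\times G_2\subset E_7$ and $G_2\times F_4\subset E_8$. They include new scalar valued Hecke eigen cusp forms on the exceptional domain, one of which has weight $24$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Liftings are the main source of cusp forms on large groups whose Hecke eigenvalues can be written down. The model example is Ikeda's lift from elliptic to Siegel modular forms (\cite{Ik01}, \cite{IY}). For classical groups, Arthur's multiplicity formula \cite{Ar13} shows that it belongs to a much larger family, in which the elliptic form is replaced by a self-dual cusp form on $\GL_m$ (see \cite{CR}, \cite{At}). For $E_7$ and $E_8$ such families are predicted by Arthur's conjectures \cite{Ar89}, but no multiplicity formula is known.

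Kim and Yamauchi \cite{KY16} carried Ikeda's construction over to the exceptional tube domain. In \cite{KY26} they applied the same ideas to the non-Hermitian group $\SO(3,n+1)$, where the lifts turn out to be residual. These constructions start from $\GL_2$, since they rest on the uniqueness of degenerate Whittaker models. On quaternionic $E_8$ there is a theory of Fourier expansions, together with a converse theorem (\cite{Po20}, \cite{Po24}). As far as we know, however, no lift from a group of rank at least two to holomorphic cusp forms on $E_7$, or to quaternionic cusp forms on $E_8$, has been constructed.

In this paper we construct one lift of each kind. On the split group the lift is residual, as in \cite{KY26}, and it is easy to obtain. We prove that this residual representation forces the existence of cusp forms on the other real forms.

Let $\A=\R\times\A_\f$ be the adele ring of $\Q$. An automorphic representation has \emph{level one} if it is unramified at every prime. Let $G^*$ be the split adjoint group of type $E_n$, where $n=7$ or $8$. Its dual group $\widehat G$ contains a commuting pair
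\[
H\times C=\Sp_6\times G_2\quad(n=7),\qquad H\times C=G_2\times F_4\quad(n=8).
\]
We start from a cuspidal representation $\tau$ of level one, of the following kind.
\begin{itemize}
\item If $n=7$, then $\tau$ is a representation of $\PGL_6(\A)$ and $L(s,\tau,\wedge^2)$ has a pole at $s=1$. Its infinitesimal character is $\{\pm a,\pm b,\pm c\}$, with $a,b,c\in\frac12+\Z$ and
\[
a-b\ge4,\qquad b-c\ge4,\qquad c\ge\tfrac32 .
\]
\item If $n=8$, then $\tau$ is a representation of $\PGL_7(\A)$ whose Satake parameters lie in $G_2(\C)$. Its infinitesimal character is $\{0,\pm v,\pm u,\pm(u+v)\}$, with $u,v\in\Z$ and
\[
v\ge9,\qquad u\ge v+2,\qquad u\ne2v .
\]
\end{itemize}
We refer to \cite{CR} and \cite{Ch} for these two classes of representations. In both cases the Satake parameter of $\tau_p$ is an element $s_p\in H$. Let $\varphi:\SL_2\to C$ be a principal homomorphism, and put
\[
c_p=s_p\cdot\varphi\bigl(\mathrm{diag}(p^{1/2},p^{-1/2})\bigr)\in\widehat G .
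\]
Let $\Pi_\f=\otimes'_p\Pi_p$, where $\Pi_p$ is the unramified representation of $G^*(\Q_p)$ with Satake parameter $c_p$. We regard $\Pi_\f$ as a representation of $G(\A_\f)$ for any form $G$ of $G^*$ which is split at all primes. Apart from $G^*$, these forms are the Hermitian group $E_{7,3}$, the quaternionic group $E_{8,4}$, and the group $E_{8,0}$ which is compact at infinity \cite{Gr}. We write $\omega_i$ for the fundamental weights in Bourbaki's numbering.

\begin{theorem}[$n=7$]\label{main7}
Let $\Pi_\infty$ be the holomorphic discrete series representation of $E_{7,3}(\R)$ whose minimal $K$-type has highest weight
\[
(a-b-4)\omega_1+(b-c-4)\omega_6+(2c+17)\omega_7 .
\]
Then $\Pi=\Pi_\infty\otimes\Pi_\f$ is a cuspidal automorphic representation of $E_{7,3}(\A)$. Its standard $L$-function, of degree $56$, is
\[
L(s,\Pi)=L(s,\tau,\wedge^3)\prod_{i=1}^3L(s+i,\tau)L(s-i,\tau).
\]
\end{theorem}

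When $a-b=b-c=4$, the lift is a scalar valued cusp form of weight $k=2c+17$ for Baily's modular group \cite{Ba}.

\begin{corollary}\label{scalar}
There is a Hecke eigen cusp form of weight $24$ on the exceptional domain which is lifted from $\GL_6$ and is not one of the lifts of \cite{KY16}. As $k\to\infty$ through even integers, the number of linearly independent cusp forms of weight $k$ given by Theorem \ref{main7} is asymptotic to a positive constant times $k^6$.
\end{corollary}

For comparison, \cite{KY16} gives about $k/12$ forms of weight $k$.

\begin{theorem}[$n=8$]\label{main8}
\begin{enumerate}
\item Let $\Pi_\infty$ be the quaternionic discrete series representation of $E_{8,4}(\R)$ whose minimal $K$-type is the representation $\mathrm{Sym}^{2u+v+27}\boxtimes V_{(v-9)\omega_7}$ of $\mathrm{SU}(2)\times E_7$. Then $\Pi_\infty\otimes\Pi_\f$ is a cuspidal automorphic representation of $E_{8,4}(\A)$. For $v=9$ it is generated by a quaternionic modular form of weight $u+18$ in the sense of \cite{Po20}.
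\item Let $\Pi_\infty$ be the representation of the compact group $E_{8,0}(\R)$ with highest weight $(v-9)\omega_7+(u-v-1)\omega_8$. Then $\Pi_\infty\otimes\Pi_\f$ is an automorphic representation of $E_{8,0}(\A)$.
\end{enumerate}
\end{theorem}

Both theorems are special cases of the following one. It is the existence part of Arthur's conjecture, in level one, for the parameter $(\tau,\varphi)$.

\begin{theorem}\label{packet}
Let $G$ be a form of $G^*$ which is split at all primes. For every member $\Pi_\infty$ of the Adams--Johnson packet of $G(\R)$ attached to $(\tau_\infty,\varphi)$, the representation $\Pi_\infty\otimes\Pi_\f$ occurs in the discrete spectrum of $G$.
\end{theorem}

\begin{remark}
The inequalities $a-b\ge4$, $b-c\ge4$ and $v\ge9$ say that the lift has regular infinitesimal character, so they cannot be dropped. The cases $c=\frac12$, $u=v+1$ and $u=2v$ are excluded because of our method. We do not prove that the multiplicity is exactly one, and we do not obtain a formula for the Fourier coefficients.
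\end{remark}

We now outline the proof. The residue of an Eisenstein series places $\Pi_\f$ in the discrete spectrum of $G^*$. We show that $\Pi_\f$ does not come from a proper endoscopic group. The stable trace formula then expresses all multiplicities, on all real forms, through a single family of numbers $a_J$ indexed by subsets of the Dynkin diagram. The residue shows that one of these numbers is non-zero. The multiplicity of a holomorphic or quaternionic discrete series is a sum of many $a_J$, and the main difficulty is that they might cancel.

We exclude this in two steps. First, we use Fourier--Jacobi coefficients to descend along $E_8\to E_7\to\Spin_{12}$, and deduce that $\Pi_\f$ cannot occur together with a very large discrete series, such as the generic one. Second, we combine this vanishing with the non-negativity of the multiplicities on all real forms at once. This turns the sum into a sum of non-negative terms.

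Several of the ingredients have precedents. Inner forms are compared through the stable trace formula in \cite{Ta} for classical groups and in \cite{Da} for $G_2$. Our Fourier--Jacobi coefficients are those of \cite{Ik94}, which are also the main tool in \cite{KY26}. The expectation that all local components of an automorphic representation are degenerate together goes back to Howe's theory of rank and to Arthur's conjectures. Clozel \cite{Cl} studied it with the averaging argument of Burger and Sarnak \cite{BS}, which we also use.

\begin{remark}
We use the stable trace formula (\cite{Ar03}, \cite{MW16}) and Arthur's classification for split $\SO_8$ and $\SO_{12}$, and also for $\SO_7$ in Corollary \ref{scalar}. The weighted fundamental lemmas and the local results assumed in those works are supplied by \cite{CL} and by the preprints \cite{HD} and \cite{AGIKMS}.
\end{remark}

The paper is organized as follows. Sections \ref{pre} and \ref{arch} fix the notation and describe the archimedean representations. The residual representation is constructed in Section \ref{res}, and the real forms are compared in Section \ref{endo}. Section \ref{FJ} contains the vanishing theorem. The main theorems are proved in Section \ref{proofs}, and the $L$-functions are computed in Section \ref{Lfun}.

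\section{Preliminaries}\label{pre}

All $L$-functions are products over the finite places, and $[G]=G(\Q)\backslash G(\A)$.

\subsection{The two commuting pairs}\label{pairs}
We identify roots with coroots, so that $(\alpha,\alpha)=2$. The Dynkin diagram is the chain $1,3,4,\dots,n$, with the node $2$ attached to $4$. For a set $J$ of nodes, let $\Phi_J$, $W_J$, $w_J$ and $\rho_J$ be the corresponding root system, Weyl group, longest element and half sum of positive roots. We omit $J$ if it is the whole diagram. Let $J^\perp$ be the set of nodes which are neither in $J$ nor adjacent to $J$. Put
\[
\begin{array}{c|c|c}
 & \Delta & \Delta'\\ \hline
n=7 & \{2,3,4,5\}\ \ (D_4) & \{2,4,5,6,7\}\ \ (A_5)\\
n=8 & \{1,\dots,6\}\ \ (E_6) & \{2,3,4,5\}\ \ (D_4)
\end{array}
\]
and let $L$ and $M$ be the standard Levi subgroups of $G^*$ attached to $\Delta$ and $\Delta'$. The branching rules for $H\times C$ are
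\begin{equation}\label{branch}
\begin{gathered}
56=(6,7)+(14',1),\qquad 133=(21,1)+(14,7)+(1,14),\\
248=(14,1)+(7,26)+(1,52),
\end{gathered}
\end{equation}
where $\wedge^3\C^6=6+14'$. We use the following two standard descriptions of the pair.

After conjugation, a maximal torus of $H$ is the connected center of $\widehat L$. Then $C$ is the fixed group of a diagram automorphism of $\widehat L_{\rm der}$, and $\varphi$ is principal in $\widehat L$. Thus $c_p=s_p\,p^{\rho_\Delta}$ with $s_p$ central in $\widehat L$. The roots outside $\Phi_\Delta$ restrict to the roots of $H$. For $n=7$, the roots $\alpha_1,\alpha_6,\alpha_7$ restrict to $e_1-e_2$, $e_2-e_3$, $2e_3$. For $n=8$, the roots $\alpha_7,\alpha_8$ restrict to the short and the long simple root.

After a different conjugation, a maximal torus of $C$ is the connected center of $\widehat M$, and $H$ lies in $\widehat M_{\rm der}=\SL_6$ or $\Spin_8$ in the usual way. The restricted roots and the relative Weyl group are those of $C$. As a representation of $H$, a long restricted root space is $\C$, and a short one is $\wedge^2\C^6$ or $\C^7\oplus\C$. No other standard Levi subgroup is conjugate to $M$.

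Let $\lambda_\tau$ be the infinitesimal character of $\tau_\infty$, viewed as a dominant element of a Cartan subalgebra of $H$. In the first description, put $\lambda=\lambda_\tau+\rho_\Delta$. For a node $i$ adjacent to $\Delta$, the number $(\rho_\Delta,\alpha_i)$ is $-3$ if $n=7$ and $-8$ if $n=8$. Hence
\begin{equation}\label{lambda}
\lambda-\rho=\begin{cases}(a-b-4)\omega_1+(b-c-4)\omega_6+(2c-1)\omega_7&(n=7),\\
(v-9)\omega_7+(u-v-1)\omega_8&(n=8).\end{cases}
\end{equation}
This is a dominant element of the root lattice. Put $\Sigma=\{i:(\lambda,\alpha_i)=1\}$. Since $\Delta^\perp=\{n\}$, our assumptions give
\begin{equation}\label{Sigma}
\Delta\subset\Sigma,\qquad n\notin\Sigma,\qquad\Sigma\cap\Delta^\perp=\emptyset .
\end{equation}

\subsection{Real and rational forms}\label{forms}
A homomorphism $x:\Z\Phi\to\Z/2$ defines a real form with a compact Cartan subgroup, in which a root $\alpha$ is non-compact if and only if $x(\alpha)=1$.

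For $n=7$, let $\X$ be the set of $x$ with $x(\alpha_2+\alpha_5+\alpha_7)=1$. It consists of two $W$-orbits, which give the split and the Hermitian form. For $n=8$, let $\X$ be the set of all $x$, and write $x=(\mu,\cdot)\bmod2$. The form is compact if $x=0$, quaternionic if $(\mu,\mu)\equiv2\bmod4$, and split otherwise.

For $x\in\X$, let $G_x$ be the adjoint $\Q$-group which has this real form and is split at all primes. Half the dimension of its symmetric space is $35$ or $27$ if $n=7$, and $0$, $56$ or $64$ if $n=8$. Its parity is therefore independent of $x$.

\subsection{Isogenies and Galois representations}\label{galois}
Let $R'\to R$ be a central isogeny of split semisimple $\Q$-groups. Discrete automorphic representations of $R$ of level one pull back to $R'$, compatibly with Satake parameters and infinitesimal characters. Every discrete automorphic representation of $R'$ of level one arises in this way \cite[Chapter 4]{CR}.

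Let $\eta$ be a cuspidal representation of $\GL_m(\A)$ with regular infinitesimal character in $\Z^m$ or $(\frac12+\Z)^m$. It has a semisimple $\ell$-adic Galois representation $r_\eta$ whose Frobenius eigenvalues are the Satake parameters, multiplied by $p^{1/2}$ in the second case \cite{HLTT}. If $\eta$ is self-dual, then it is tempered at all places, and the Hodge--Tate weights of $r_\eta$ are given by the infinitesimal character (see \cite{Ca}, \cite{PT}). This applies to $\tau$, so $s_p$ is a compact element.

We call a prime $p$ \emph{regular} if no root of $H$ is trivial on $s_p$. The Hodge--Tate weights of $r_\tau$ are distinct. By Sen's theorem, the Zariski closure of its image contains an element with distinct eigenvalues. Hence regular primes exist.

\begin{lemma}\label{big}
Let $n=8$. For a suitable $\ell$, the image of $r_\tau$ has Zariski closure $G_2$. In particular, the regular primes have density one. If $r'$ is an $\ell$-adic representation of dimension at most $6$, then the Zariski closure of the image of $(r_\tau,r')$ contains $G_2\times\{1\}$.
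\end{lemma}

\begin{proof}
The image lies in $G_2$ by \cite{Ch}, and $r_\tau$ is irreducible for some $\ell$ by \cite[Theorem D]{PT}. The identity component of the closure is non-trivial. By Clifford theory, either it is irreducible, or it is a torus whose seven weights are permuted transitively. The second case is impossible because $0$ is a weight. So the identity component is $G_2$ or a principal $\PGL_2$, and the latter would force $u=2v$. The last assertion follows from Goursat's lemma, since $\g_2$ does not embed in $\mathfrak{gl}_6$.
\end{proof}

\section{Cohomological representations at the archimedean place}\label{arch}

Let $x\in\X$ and $J\subset\Sigma$. The standard parabolic subalgebra $\mathfrak q_J$ is stable under the Cartan involution of $G_x(\R)$. Let $L_{x,J}$ be the corresponding real Levi subgroup. Since $n\notin J$, its derived group is simply connected, and so $L_{x,J}$ is connected. Put
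\[
A(x,J)=A_{\mathfrak q_J}(\lambda-\rho),\qquad q(x,J)=\#\{\alpha\in\Phi_J^+:x(\alpha)=1\}.
\]
We call $(x,J)$ \emph{reduced} if $x$ does not vanish identically on any component of $J$. We recall three facts from \cite{VZ}, \cite{SR} and \cite{AJ} (see also \cite[\S5]{Ar89}).

\begin{enumerate}
\item[(C1)] The $A(x,J)$ are exactly the irreducible unitary representations of the groups $G_x(\R)$ with infinitesimal character $\lambda$. The $A(x,\emptyset)$ are the discrete series. For fixed $J$, we have $A(x,J)\simeq A(x',J)$ if and only if $x'\in W_Jx$. Deleting from $J$ a component on which $x$ vanishes does not change $A(x,J)$.

\item[(C2)] The Langlands parameter of $A(x,J)$ restricts to $z\mapsto z^\lambda\bar z^{-w\lambda}$ on $\C^\times$. Here $w\in W_J$ is the action of the Cartan involution on a maximally split Cartan subgroup of $L_{x,J}$, with an Iwasawa ordering of the roots. If $(x,J)$ is reduced, then $w$ has support $J$. We have $w=w_J$ if and only if $L_{x,J}$ is quasi-split. If it is not quasi-split, then the discrete series in the Langlands data has a compact simple root \cite[Theorem 6.16]{VZ}. For fixed $J$, the representations $A(x,J)$ of $G^*(\R)$ with $L_{x,J}$ quasi-split form one $L$-packet.

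\item[(C3)] Let $G$ be one of the groups $G_x$, and put
\[
S_J^G=\sum_{x\in W_J\backslash\X,\ G_x=G}(-1)^{q(x,J)}A(x,J).
\]
This virtual character is stable, and it is the transfer of $S_J^{G^*}$. No sign intervenes, because of the parity noted in Section \ref{forms}.
\end{enumerate}

The packet in Theorem \ref{packet} consists of the $A(x,\Delta)$ with $G_x=G$.

\begin{lemma}\label{span}
Let $\Theta$ be a stable linear combination of irreducible unitary characters of $G^*(\R)$ with infinitesimal character $\lambda$. Then $\Theta$ is a linear combination of the $S_J^{G^*}$ with $J\subset\Sigma$.
\end{lemma}

\begin{proof}
Call the length of the Langlands exponent of a representation its \emph{size}. By (C2), the size of $A(x,J)$ is $\frac12|\rho_J-w\rho_J|$. This is at most $|\rho_J|$, with equality if and only if $L_{x,J}$ is quasi-split.

Let $\pi$ be a constituent of $\Theta$ of maximal size. All constituents of a standard module, other than its Langlands quotient, have smaller size than that quotient. So each member of the $L$-packet of $\pi$ has the same coefficient in $\Theta$ as its standard module has when $\Theta$ is expanded in standard modules. By stability, these coefficients are constant on the $L$-packet \cite{Sh}. Hence the whole packet occurs in $\Theta$, with a single coefficient.

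Since $G^*$ is split, some member of the packet has a generic standard module. It is of the form $A(x,J)$. A generic discrete series has no compact simple root \cite{Vo}, so $L_{x,J}$ is quasi-split. Thus the packet is the part of $S_J^{G^*}$ of maximal size, and the signs of its members in $S_J^{G^*}$ agree. Subtracting a multiple of $S_J^{G^*}$ removes the packet, and otherwise changes only terms of smaller size. There are finitely many representations with infinitesimal character $\lambda$, so this process terminates.
\end{proof}

\section{The lift to the split group as residual spectrum}\label{res}

The adjoint group of $M$ is $\PGL_6$ or $\PGSO_8$.

\begin{lemma}\label{sigma}
There is a cuspidal representation $\sigma$ of $M_{\rm ad}(\A)$ of level one with Satake parameters $s_p$, such that $\sigma_\infty$ is tempered and its parameter restricts to $z\mapsto(z/\bar z)^{\lambda_\tau}$ on $\C^\times$.
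\end{lemma}

\begin{proof}
For $n=7$ we take $\sigma=\tau$. Let $n=8$. By \cite[Theorem 1.5.2]{Ar13}, the parameter $1\boxplus\tau$ gives a discrete representation of split $\SO_8$ of level one, with a generic discrete series at infinity. It comes from a representation $\sigma$ of $\PGSO_8$ of level one, which is cuspidal by \cite{Wa}. The Satake parameters of $\sigma$ are $\varepsilon_ps_p$, where $\varepsilon_p=\pm1$ lies in the kernel of $\Spin_8\to\SO_8$. We have to remove these signs.

Pull $\sigma$ back along a triality conjugate of $\SO_8\to\PGSO_8$. The resulting Arthur parameter $\psi$ has Satake parameters $\varepsilon_p(1\oplus s_p)$, and the same infinitesimal character as $1\boxplus\tau$. It is tempered at all primes, and $L(s,\psi\times\psi)$ has a double pole at $s=1$. So $\psi$ is a sum of two self-dual cuspidal representations.

Suppose that neither of them has rank one. Only the weight $0$ is repeated in $\psi$, so one summand $\eta$ is regular, of rank between $2$ and $6$. For every $(g,h)$ in the Zariski closure of the image of $(r_\tau,r_\eta)$, each eigenvalue of $h^2$ is an eigenvalue of $g^2$. By Lemma \ref{big} we may replace $g$ by $1$. Then all eigenvalues of $r_\eta$ are $\pm1$. This is impossible, since $r_\eta$ has a non-zero Hodge--Tate weight.

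Therefore $\psi=1\boxplus\tau'$. If $\varepsilon_p=-1$, then $-1$ is an eigenvalue of $s_p$, and this happens for a set of primes of density zero. Hence $r_{\tau'}\simeq r_\tau$ and $\tau'=\tau$. It follows that, for every $p$, the elements $\varepsilon_ps_p$ and $s_p$ have the same eigenvalues in all three $8$-dimensional representations. So they are conjugate in $\Spin_8$.
\end{proof}

Let $m(x,J)$ be the multiplicity of $A(x,J)\otimes\Pi_\f$ in the discrete spectrum of $G_x$.

\begin{prop}\label{residue}
There is $x_0\in\X$ such that $(x_0,\Delta)$ is reduced and $m(x_0,\Delta)\ge1$.
\end{prop}

\begin{proof}
Pull $\sigma$ back to $M(\A)$, and let $P$ be the standard parabolic subgroup with Levi factor $M$. Let $E(f,s)$ be the Eisenstein series on $G^*$ attached to a section $f=f_\infty\otimes f^0$, with $f^0$ spherical. Here $s$ lies in a Cartan subalgebra of $C$. The constant term along $P$ is a sum over the Weyl group of $C$. By the Gindikin--Karpelevich formula, the term of $w$ is
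\begin{equation}\label{GK}
\prod_{\beta>0,\ w\beta<0}\frac{L_\beta(\beta(s))}{L_\beta(\beta(s)+1)}\cdot M_\infty(w,s)f_\infty\otimes f^0,
\end{equation}
where $\beta$ runs over roots of $C$. For long $\beta$ we have $L_\beta=\zeta$. For short $\beta$, the function $L_\beta(z)$ is $L(z,\tau,\wedge^2)$ if $n=7$, and $\zeta(z)L(z,\tau)$ if $n=8$. In every case $L_\beta$ has a simple pole at $1$, and it is holomorphic and non-zero for $\mathrm{Re}(z)>1$. Since $\sigma_\infty$ is tempered, $M_\infty(w,s)$ is holomorphic in the open positive chamber.

Let $\nu$ be the point at which every simple root of $C$ takes the value $1$. Multiply \eqref{GK} by $\prod_{\beta\text{ simple}}(\beta(s)-1)$. The product is holomorphic at $\nu$, and it vanishes there unless $w$ is the longest element $w_0$. Hence the same multiple of $E(f,s)$ is holomorphic at $\nu$, and its value has the single cuspidal exponent $-\nu$. This value is square integrable by Langlands' criterion \cite[I.4.11, IV.1.9]{MW95}.

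These residues are Hecke eigenfunctions with parameters $s_pp^\nu=c_p$. As $f_\infty$ varies, they span a copy of the image of $M_\infty(w_0,\nu)$, which is the Langlands quotient. It is unitary, so it equals $A(x_0,J)$ for a reduced pair $(x_0,J)$. In the first description of Section \ref{pairs}, its parameter on $\C^\times$ is
\[
z^{\lambda_\tau+\rho_\Delta}\,\bar z^{-\lambda_\tau+\rho_\Delta}=z^\lambda\bar z^{-w_\Delta\lambda}.
\]
Since $\lambda$ is regular, (C2) gives $J=\Delta$.
\end{proof}

\section{Comparison of the real forms}\label{endo}

\subsection{The lift is not endoscopic}

\begin{prop}\label{noendo}
Let $R$ be a split semisimple group whose dual is a proper subgroup of $\widehat G$ of rank $n$. Then $R$ has no discrete automorphic representation of level one whose Satake parameters and infinitesimal character map to $(c_p)_p$ and $\lambda$.
\end{prop}

\begin{proof}
Suppose that $\pi$ is such a representation. By Section \ref{galois} we may replace $R$ by its adjoint group. Let $\Phi_R\subset\Phi$ be its root system.

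\emph{Step 1: the type of $R$.} Let $p$ be regular. After conjugating $\Phi_R$ by $W$, the parameter of $\pi_p$ is $t\,p^{\rho_\Delta}$, where $t$ is compact and maps to $s_p$. The roots of $R$ which are trivial on $t$ form the system $\Phi'=\Phi_R\cap\Phi_\Delta$. This is the root system of a Levi subgroup $R'$ of $R$, and the stabilizer of $t$ in $W(\Phi_R)$ is $W(\Phi')$.

By the reduction to real infinitesimal character \cite{BM}, the representation $\pi_p$ is irreducibly induced from a unitary unramified representation of $R'(\Q_p)$ with the same parameter. The spherical function of the latter is bounded. So $\rho_\Delta$ lies in the convex hull of $W(\Phi')\rho'$, where $\rho'$ is the half sum of the positive roots in $\Phi'$. In particular $|\rho_\Delta|\le|\rho'|$. If $\Phi'\ne\Phi_\Delta$, then
\[
(\rho',\rho')\le(\rho',\rho_\Delta)<(\rho_\Delta,\rho_\Delta),
\]
because $(\alpha,\rho_\Delta)\ge1$ for all $\alpha\in\Phi_\Delta^+$. Hence $\Phi_\Delta\subset\Phi_R$.

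By the Borel--de Siebenthal classification, $R$ has type $D_6+A_1$ or $D_4+3A_1$ if $n=7$, and type $E_7+A_1$ or $E_6+A_2$ if $n=8$. Write $\pi=\pi_0\boxtimes\pi_1\boxtimes\cdots$, where the $\pi_i$ with $i\ge1$ belong to the factors of type $A$. These factors are orthogonal to $\Phi_\Delta$, so each such $\pi_i$ is tempered at $p$. It is therefore a cuspidal representation of $\PGL_2$ or $\PGL_3$. It is regular algebraic, since it is unitary and $\lambda$ is regular and integral.

\emph{Step 2: $n=8$.} At every regular prime, some ratio of two Satake eigenvalues of $\pi_1$ is the value of a root of $G_2$ at $s_p$. Hence the polynomial
\[
\prod_{\beta\text{ root of }G_2}\det\bigl(\beta(g)-\mathrm{Ad}(h)\bigr)
\]
vanishes on the Zariski closure of the image of $(r_\tau,r_{\pi_1})$. It does not vanish on $G_2\times\{1\}$. This contradicts Lemma \ref{big}.

\emph{Step 3: type $D_4+3A_1$.} At a regular prime $\pi_0$ is one-dimensional. By strong approximation $\pi_0$ is a character of level one, so it is trivial. Under $\widehat R$ we have
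\[
56=(8_v,2,1,1)+(8_s,1,2,1)+(8_c,1,1,2)+(1,2,2,2).
\]
By \eqref{branch}, the eigenvalues of $c_p$ of absolute value $p^3$ on $56$ are those of $p^3s_p$. Comparing them for all $p$ gives $\tau=\pi_1\boxplus\pi_2\boxplus\pi_3$. This contradicts the cuspidality of $\tau$ \cite{JS}.

\emph{Step 4: type $D_6+A_1$.} Here $56=(12,2)+(32,1)$. Let $\psi=\boxplus_i\eta_i[b_i]$ be the Arthur parameter of the pullback of $\pi_0$ to $\SO_{12}$. Since $\pi_1$ is tempered, the Satake eigenvalues of $\psi$ have absolute values in $p^\Z$ for every $p$. Those of $\eta_i$ have absolute values strictly between $p^{-1/2}$ and $p^{1/2}$ \cite{JS}. So every $b_i$ is odd, and every $\eta_i$ is tempered at all primes. At a regular prime the exponents of $\psi$ are $\pm3,\pm2,\pm1$ and six zeros. Thus
\[
\psi=1[7]\boxplus\eta,
\]
where $\eta$ has rank $5$ and is a sum of distinct cuspidal representations of orthogonal type.

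For every $p$, the parameter of $\pi_{0,p}$ is therefore $p^{(3,2,1,0,0,0)}$ times a compact element of $\Spin_6=\SL_4$. We compare again the eigenvalues of absolute value $p^3$. Denoting families of Satake parameters by the same letters as the representations, we obtain a family $B=(B_p)$ in $\SL_4$ with
\[
\tau=\pi_1+B,\qquad\wedge^2B=1+\eta .
\]
In particular $B$ is self-dual. It follows that
\begin{align*}
\wedge^2\tau&=2+\pi_1\otimes\tau-\pi_1\otimes\pi_1+\eta,\\
(\tau-\pi_1)\otimes(\tau-\pi_1)&=1+\eta+\wedge^2\eta .
\end{align*}
Now compare the orders of the poles of the corresponding $L$-functions at $s=1$. The first identity shows that $L(s,\eta)$ has no pole. The left side of the second identity has a double pole, so $L(s,\eta,\wedge^2)$ has a pole. This is impossible for a sum of distinct orthogonal representations.
\end{proof}

\subsection{A formula for all multiplicities}

\begin{prop}\label{mult}
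There are numbers $a_J$, for $J\subset\Sigma$, with the following property. For $I\subset\Sigma\cap J^\perp$, put
\[
F(J,I)=\sum_{I'\subset I}a_{J\cup I'} .
\]
Then, for every reduced pair $(x,J)$ with $x\in\X$,
\begin{equation}\label{multformula}
m(x,J)=(-1)^{q(x,J)}F\bigl(J,\{i\in\Sigma\cap J^\perp:x(\alpha_i)=0\}\bigr).
\end{equation}
\end{prop}

\begin{proof}
Let $G$ be one of the $G_x$. We use the part with infinitesimal character $\lambda$ of the stabilized discrete trace formula (\cite{Ar03}, \cite[Chapter X]{MW16}):
\[
I^G_{{\rm disc},\lambda}(f)=\sum_R\iota(G,R)\,S^R_{{\rm disc},\lambda}(f^R).
\]
We take $f=f_\infty\otimes f_\f$, with $f_\f$ in the spherical Hecke algebra $\mathcal H$. Since $\lambda$ is regular, proper Levi subgroups do not contribute to $I_{{\rm disc},\lambda}$. So it is the trace on the discrete spectrum, both for $G$ and for the endoscopic groups.

A spherical function has zero transfer to a ramified endoscopic datum \cite[Proposition 7.5]{Ko}, and $\Q$ has no non-trivial unramified extension. Hence only split groups $R$ contribute, with $\widehat R$ semisimple of rank $n$. For these, the transfer on $\mathcal H$ is dual to the inclusion $\widehat R\subset\widehat G$, by the fundamental lemma \cite{Ha}. The same remarks apply to the stabilization for $R$ itself.

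Fix $f_\infty$. By induction on $\dim R$, each term with $R\ne G^*$ is a finite linear combination of characters of $\mathcal H$. These characters come from discrete representations of groups as in Proposition \ref{noendo}. None of them is the character of $\Pi_\f$.

We now take the coefficient of that character on both sides. Let $\Theta^G$ be the sum of the $\pi_\infty$ with infinitesimal character $\lambda$, each counted with the multiplicity of $\pi_\infty\otimes\Pi_\f$ in the discrete spectrum of $G$. Since $\iota(G,G^*)=1$, we find that $\Theta^{G^*}$ is stable and that $\Theta^G$ is its transfer. By Lemma \ref{span} and (C3), we have $\Theta^G=\sum_Ja_JS_J^G$, with $a_J$ independent of $G$.

Let $(x,J)$ be reduced. By (C1) and (C2), the representation $A(x,J)$ occurs in $S^G_{J'}$ if and only if $J'=J\cup I'$, where $I'\subset J^\perp$ and $x$ vanishes on $I'$. Its coefficient is then $(-1)^{q(x,J)}$. This proves \eqref{multformula}.
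\end{proof}

\section{Fourier--Jacobi coefficients and a vanishing theorem}\label{FJ}

The associated variety of the annihilator of an irreducible representation $\pi_\infty$ is the closure of a complex nilpotent orbit, which we denote by $\mathcal O(\pi_\infty)$. The aim of this section is the following theorem. Its proof does not use the trace formula.

\begin{theorem}\label{purity}
Suppose that $\pi_\infty\otimes\Pi_\f$ is a cuspidal representation of $G^*(\A)$. Then the centralizer of every element of $\overline{\mathcal O(\pi_\infty)}$ has dimension at least $10$ if $n=7$, and at least $29$ if $n=8$.
\end{theorem}

\subsection{The Jacobi groups}
Let $\sG_8\supset\sG_7\supset\sG_6$ be the split simply connected groups of types $E_8$, $E_7$ and $D_6$, with Lie algebras $\g_m$. For $m=7,8$, let $Q$ be the standard Heisenberg parabolic subgroup of $\sG_m$, and let $N=N_m$ be its unipotent radical. The Levi factor of $Q$ has derived group $\sG_{m-1}$. We have $\mathfrak n_m=V\oplus\langle e\rangle$, where $e$ is central and $V$ is symplectic of dimension $32$ or $56$. The Jacobi group is $\mathcal J=\sG_{m-1}\ltimes N$.

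Fix the standard character $\psi_0$ of $\Q\backslash\A$. For $t\in\Q^\times$, let $\omega_t$ be the Weil representation with central character $\psi_0(t\,\cdot)$. A root $\SL_2$ of $\sG_{m-1}$ acts on $V$ by $8$ or $12$ copies of its standard representation, together with a trivial representation. These numbers are even, so the metaplectic cover splits over $\sG_{m-1}$. Thus $\omega_t$ is a representation of $\mathcal J(\A)$.

Let $X\in\g_m^*$ with $X(e)\ne0$. Let $y\in V$ be defined by $X(y')=X([y,y'])$ for all $y'\in V$. Define $\mu(X)\in\g_{m-1}^*$ by
\begin{equation}\label{moment}
\mu(X)(A)=X(A)-\tfrac12X([y,[y,A]]).
\end{equation}
This is the restriction to $\g_{m-1}$ of any $N$-conjugate of $X$ which vanishes on $V$. So $\mu$ is invariant under $N$, and equivariant under the Levi factor of $Q$.

Let $S_8\subset\sG_8$ and $S_7\subset\sG_7$ be the standard subgroups of types $E_6$ and $D_4$. Let $S_6\subset\sG_6$ be a root $\SL_2$. Let $\Omega_m\subset\g_m^*$ be the Zariski closure of $\sG_m\cdot(\g_m^*)^{S_m}$. It is irreducible.

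\begin{lemma}\label{geom}
If $X\in\Omega_m$ and $X(e)\ne0$, then $\mu(X)\in\Omega_{m-1}$. The set $\Omega_6$ contains no regular element.
\end{lemma}

\begin{proof}
We have $S_m\subset\sG_{m-1}$. We claim that the stabilizer in $S_m$ of a generic vector of $V$ contains a conjugate of $S_{m-1}$.

For $m=8$ we have $V=27+27^*+1+1$. A generic vector of $27$ has stabilizer $F_4$. In this group, a generic element of the exceptional Jordan algebra has stabilizer $\Spin_8$.

For $m=7$ we have $V=2\cdot8_s+2\cdot8_c$. Two generic vectors of $8_s$ have stabilizer $\SL_4$, under which $8_c=4+4^*$. Two generic vectors and two generic covectors have stabilizer $\SL_2$. This proves the claim.

Let $N^-$ be opposite to $N$. The elements $qn^-Y$, with $q\in Q$, $n^-\in N^-$ generic and $Y$ fixed by $S_m$, are dense in $\Omega_m$. The centralizer of $n^-$ in $S_m$ fixes $n^-Y$, and hence it fixes $\mu(n^-Y)$. By the claim, $\mu(qn^-Y)\in\Omega_{m-1}$ whenever it is defined. The first assertion follows by continuity. The second holds because the regular elements form an open set and have abelian centralizers.
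\end{proof}

\subsection{The non-archimedean case}

\begin{defin}
A smooth representation $\pi$ of $\sG_m(\Q_p)$ is \emph{small} if it has the following property. Let $U$ be a unipotent $\Q_p$-subgroup, and let $\xi$ be a character of its Lie algebra. If the space $\pi_{U,\xi}$ of coinvariants for $\psi_0\circ\xi\circ\log$ is non-zero, then $\xi$ is the restriction of an element of $\Omega_m(\overline\Q_p)$.
\end{defin}

Taking coinvariants is exact. So subquotients and sums of small representations are small.

\begin{lemma}\label{small}
\begin{enumerate}
\item The pullback of $\Pi_p$ to $\sG_n(\Q_p)$ is small.
\item If $\pi$ is a small representation of $\sG_m(\Q_p)$, with $m=7$ or $8$, then $(\pi\otimes\omega_{t,p}^\vee)_N$ is a small representation of $\sG_{m-1}(\Q_p)$.
\item A small representation of $\sG_6(\Q_p)$ has no Whittaker functional.
\end{enumerate}
\end{lemma}

\begin{proof}
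(1) Since $c_p=s_pp^{\rho_\Delta}$, the representation $\Pi_p$ is a subquotient of a representation induced from a character of the standard parabolic subgroup $P_\Delta$. Suppose that the induced representation has non-zero $(U,\xi)$-coinvariants. By Bruhat theory \cite[Theorems 6.9 and 6.15]{BZ}, the form $\xi$ vanishes on $\mathfrak u\cap\mathrm{Ad}(g)\mathfrak p_\Delta$ for some $g$. So it extends to an element of $\mathrm{Ad}(g)\mathfrak p_\Delta^\perp$.

The Killing form identifies $\mathfrak p_\Delta^\perp$ with the nilradical $\mathfrak u_\Delta$. Let $\mathfrak z$ be the center of the Levi subalgebra. Then $\mathfrak z$ is fixed by $S_n$, and $P_\Delta\cdot\mathfrak z$ is dense in $\mathfrak z+\mathfrak u_\Delta$. Hence $\mathfrak p_\Delta^\perp\subset\Omega_n$.

(2) Let $(U,\xi)$ be a pair for $\sG_{m-1}$, and choose a $U$-stable Lagrangian $V_0\subset V$. Put $U'=U\ltimes\exp(V_0\oplus\langle e\rangle)$. Extend $\xi$ to a character $\xi'$ of its Lie algebra by $\xi'(V_0)=0$ and $\xi'(e)=t$. In the Schr\"odinger model, the restriction of $\omega_{t,p}$ to $UN$ is compactly induced from a character of $U'$. Hence
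\[
\bigl((\pi\otimes\omega_{t,p}^\vee)_N\bigr)_{U,\xi}\simeq\pi_{U',\xi'} .
\]
If this space is non-zero, then $\xi'$ extends to some $X\in\Omega_m$. Since $X$ vanishes on $V_0$, the vector $y$ in \eqref{moment} lies in $V_0$. So $[y,[y,A]]=0$ for $A\in\mathfrak u$, and $\mu(X)$ extends $\xi$. Now apply Lemma \ref{geom}.

(3) An element of $\g_6^*$ which restricts to a non-degenerate character of a maximal nilpotent subalgebra is regular, by Kostant's theorem. It does not lie in $\Omega_6$.
\end{proof}

\subsection{The global case}
Let $\mathcal A_m$ be the space of smooth functions $\phi$ on $[\sG_m]$ with the following properties. The function $\phi$ is fixed by a compact open subgroup of $\sG_m(\A_\f)$, all its derivatives are rapidly decreasing, and for almost all $p$ it generates a small representation of $\sG_m(\Q_p)$. This space is stable under $U(\g_m)$ and $\sG_m(\A_\f)$. Put
\[
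\mathfrak j_6=\g_6,\qquad\mathfrak j_m=\mathfrak j_{m-1}\ltimes\mathfrak n_m\quad(m=7,8).
\]

\begin{prop}\label{estimate}
For $m=6,7,8$, there are $z_0,\dots,z_r\in U(\mathfrak j_m)$, with $\deg z_0>\deg z_i$ for $i\ge1$, such that
\begin{equation}\label{ineq}
\|z_0\phi\|^2\le\sum_{i=1}^r\|z_i\phi\|^2\qquad\text{for all }\phi\in\mathcal A_m .
\end{equation}
Here the norm is that of $L^2([\sG_m])$.
\end{prop}

\begin{proof}
\emph{The case $m=6$.} Let $\phi\in\mathcal A_6$ and $\widetilde\sG=\GSpin_{12}$. Choose a compact open subgroup $\widetilde K=\prod_p\widetilde K_p$ of $\widetilde\sG(\A_\f)$ whose intersection $K$ with $\sG_6(\A_\f)$ fixes $\phi$. Since $\Q^\times\cap\R_{>0}\widehat\Z^\times=1$, the space $[\sG_6]/K$ is an open and closed part of $[\widetilde\sG]/\R_{>0}\widetilde K$. We extend $\phi$ by zero. For almost all $p$, the $\sG_6(\Q_p)$-module generated by the extension embeds in a finite sum of $\widetilde K_p$-conjugates of the module generated by $\phi$. So the $\widetilde\sG(\Q_p)$-module which it generates is small as a $\sG_6(\Q_p)$-module.

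Now expand $\phi$ spectrally in irreducible unitary automorphic representations $\pi$ of $\widetilde\sG(\A)$. The modules above have countable dimension, so they map to almost every $\pi$ in this expansion. By Lemma \ref{small}(3), for almost every such $\pi$, the component $\pi_p$ is unramified and non-generic for almost all $p$.

By the theorem of Cai, Friedberg and Kaplan \cite[Theorem 0.1]{CFK}, every irreducible automorphic representation of $\widetilde\sG(\A)$ has a transfer to $\GL_{12}(\A)$, compatible with almost all Satake parameters and with the infinitesimal character. Write the isobaric transfer of $\pi$ as $\boxplus_i\eta_i|\cdot|^{t_i}$, with $\eta_i$ unitary cuspidal and $t_i\in\R$.

Suppose that all $t_i$ are zero. By the bound of \cite{JS}, no root takes the value $p^{\pm1}$ on the parameter of $\pi_p$. Then $\pi_p$ is generic \cite{Li}, which is a contradiction. So some $t_i$ is non-zero.

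The representations $\pi_p$ are unitary. Hence $|t_i|\le5$, and, by the uniqueness of isobaric decompositions, $\eta_i|\cdot|^{-t_i}$ also occurs in the transfer. Let $\Lambda\in\mathfrak{so}_{12}(\C)$ be the infinitesimal character of $\pi$ for $\g_6$, and let $\Lambda_1,\dots,\Lambda_{12}$ be its eigenvalues. We conclude that two of them differ by at most $10$.

The non-zero invariant polynomial $\delta(\Lambda)=\prod_{i\ne j}(\Lambda_i-\Lambda_j)$ has degree $132$. On the spectrum of $\phi$ it satisfies $|\delta(\Lambda)|\ll(1+|\Lambda|)^{130}$. Let $p_1,\dots,p_6$ be basic invariants. Their degrees $d_i$ divide $120$, and $|\Lambda|\ll\max_i|p_i(\Lambda)|^{1/d_i}$. Hence
\[
|\delta(\Lambda)^{120}|^2\ll1+\sum_i\bigl|p_i(\Lambda)^{130\cdot120/d_i}\bigr|^2,
\]
with an absolute constant. The Harish-Chandra isomorphism and the Plancherel formula now give \eqref{ineq}, with $z_i$ in the center of $U(\g_6)$.

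\emph{From $m-1$ to $m$.} For $A\in\g_{m-1}$, there is a quadratic element $q_A\in U(\mathfrak n_m)$ such that $e^{-1}q_A$ acts as $A$ in every $\omega_t$. The map $A\mapsto A-e^{-1}q_A$ extends to a homomorphism
\[
\kappa:U(\mathfrak j_{m-1})\longrightarrow U(\mathfrak j_m)[e^{-1}].
\]
On symbols it is composition with $\mu$. Let $z_i$ be the elements already found for $m-1$, and fix $k>\deg z_0$. Then $z_i'=e^k\kappa(z_i)$ lies in $e\,U(\mathfrak j_m)$ and has degree $k+\deg z_i$.

For $\phi\in\mathcal A_m$ and a factorizable smooth vector $\Psi\in\omega_t$, consider the Fourier--Jacobi coefficient
\[
\phi_{t,\Psi}(g)=\int_{[N]}\phi(ng)\,\overline{\theta_{t,\Psi}(ng)}\,dn,\qquad g\in\sG_{m-1}(\A),
\]
where $\theta_{t,\Psi}$ is the theta function. All its derivatives are rapidly decreasing. By Lemma \ref{small}(2), it lies in $\mathcal A_{m-1}$. The definition of $\kappa$ gives
\[
(z_i'\phi)_{t,\Psi}=(2\pi\sqrt{-1}\,t)^k\,z_i(\phi_{t,\Psi}).
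\]
Since $e$ divides $z_i'$, the restriction of $z_i'\phi$ to $\mathcal J(\A)$ has no constant term along the center of $N$. Let $\Psi$ run over an orthonormal basis of $\omega_t$. Parseval's identity on $[N]$ yields
\[
\int_{[\mathcal J]}|z_i'\phi|^2=\sum_{t\in\Q^\times}\sum_\Psi|2\pi t|^{2k}\,\|z_i(\phi_{t,\Psi})\|^2 .
\]
Put $\Xi=\sum_{i\ge1}|z_i'\phi|^2-|z_0'\phi|^2$. We apply the last formula and the induction hypothesis to the translates of $\phi$, and obtain
\begin{equation}\label{positive}
\int_{[\mathcal J]}\Xi(hg)\,dh\ge0\qquad\text{for all }g\in\sG_m(\A_\f).
\end{equation}

We finish as in \cite{BS}. Let $K$ be a compact open subgroup fixing $\phi$, and let $g_j\to\infty$ in $\sG_m(\Q_2)$. Let $\Xi_j(h)$ be the average of $\Xi(hkg_j)$ over $k\in K$. By strong approximation and the Howe--Moore theorem, $\Xi_j$ converges weakly in $L^2([\sG_m])$ to the mean value of $\Xi$. The $\Xi_j$ are $K$-invariant, and they and their first derivatives are uniformly bounded. So they converge pointwise. Since $[\mathcal J]$ has finite volume, \eqref{positive} shows that the mean value of $\Xi$ is non-negative. This is \eqref{ineq} for the $z_i'$.
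\end{proof}

\subsection{The archimedean case}
Let $\g=\g_n\otimes\C$, and let $\mathfrak r$ be the maximal standard parabolic subalgebra obtained by deleting the node $1$. It contains $\mathfrak j_n$.

\begin{lemma}\label{transversal}
Let $\mathfrak s\subset\g$ be a subspace which meets every conjugate of $\mathfrak r$ non-trivially. Then $\dim\mathfrak s\ge10$ if $n=7$, and $\dim\mathfrak s\ge29$ if $n=8$.
\end{lemma}

\begin{proof}
The subspaces of a given dimension with this property form a closed invariant subset of a Grassmannian. By Borel's fixed point theorem, we may assume that $\mathfrak s$ is stable under the standard Borel subgroup. The opposite of $\mathfrak r$ is conjugate to $\mathfrak r$, so $\mathfrak s$ is not contained in the nilradical $\mathfrak u$ of $\mathfrak r$.

The image of $\mathfrak s$ in $\g/\mathfrak u$ thus contains a line fixed by the Borel subgroup. This line lies in $\mathfrak r/\mathfrak u$, because $\mathfrak r$ is the normalizer of $\mathfrak u$. So $\mathfrak s$ contains either the center of the Levi subalgebra, or the highest root space of its factor $D_{n-1}$.

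In the first case $\mathfrak s$ contains $\mathfrak u$, which has dimension $33$ or $78$. In the second case $\mathfrak s$ contains the root space of every root
\[
\alpha\ge\alpha_2+\alpha_3+2(\alpha_4+\dots+\alpha_{n-1})+\alpha_n .
\]
These are the roots in which $\alpha_{n-1}$ has coefficient at least $2$. There are $10$ of them in $E_7$, and $27+2$ in $E_8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{purity}]
Pull the cusp forms back to $\sG_n(\A)$. By Lemma \ref{small}(1) they lie in $\mathcal A_n$. So \eqref{ineq} holds for all smooth vectors of some irreducible constituent $\pi$ of the pullback of $\pi_\infty$. Put $\mathcal O=\mathcal O(\pi)=\mathcal O(\pi_\infty)$. Let $d=\deg z_0$, and let $P_0$ be the symbol of $z_0$. It is a non-zero polynomial on $\mathfrak r^*$. We claim that it vanishes on the image of $\mathcal O$.

For $f\in C_c^\infty(\g_n(\R))$, put $f_\epsilon(Y)=\epsilon^{-\dim\g}f(Y/\epsilon)$. Let $\tilde f_\epsilon$ be the push-forward of $f_\epsilon\,dY$ by the exponential map. By Barbasch and Vogan \cite{BV},
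\[
\lim_{\epsilon\to0}\epsilon^{\frac12\dim\mathcal O}\operatorname{tr}\pi(\tilde f_\epsilon)=\int\hat f\,d\beta ,
\]
where $\beta$ is a non-zero linear combination of the invariant measures on the real forms of $\mathcal O$.

Let $z\in U(\g)$ have degree at most $d$, and let $P$ be its symbol in degree $d$. We can write $(z\tilde f_\epsilon)^**(z\tilde f_\epsilon)=\epsilon^{-2d}\,\tilde h_\epsilon$, with a test function $h$ which depends on $\epsilon$. The rescaled group law converges smoothly to addition. So $h$ converges in $C_c^\infty$ to the function with Fourier transform $|P|^2|\hat f|^2$. By the Banach--Steinhaus theorem,
\[
\lim_{\epsilon\to0}\epsilon^{\frac12\dim\mathcal O+2d}\,\|\pi(z)\pi(\tilde f_\epsilon)\|_{\rm HS}^2=\int|P|^2|\hat f|^2\,d\beta .
\]
This limit is zero for $z_1,\dots,z_r$. By \eqref{ineq} it is also zero for $z_0$, for every $f$. Polarizing, we get $|P_0|^2\beta=0$. So $P_0$ vanishes on a real form of $\mathcal O$, which is Zariski dense in $\mathcal O$. This proves the claim.

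The projection $\mathcal O\to\mathfrak r^*$ is therefore not dominant, so it is nowhere submersive. The tangent space of $\mathcal O$ at $X$ is the annihilator of the centralizer $\g^X$. Hence $\g^X\cap\mathfrak r\ne0$ for all $X\in\mathcal O$. In other words, $\g^X$ meets every conjugate of $\mathfrak r$. Lemma \ref{transversal} gives the bound on $\mathcal O$, and hence on its closure.
\end{proof}

\begin{corollary}\label{vanish}
We have $F(\emptyset,\emptyset)=0$. If $n=8$, we also have $F(\emptyset,\Sigma\cap\{6,7\})=0$.
\end{corollary}

\begin{proof}
A discrete automorphic representation which is tempered at infinity is cuspidal \cite{Wa}. The closure of $\mathcal O(A(x,\emptyset))$ contains every sum $X$ of root vectors for positive non-compact roots \cite{Ya}. So $m(x,\emptyset)=0$ whenever $G_x$ is split and some such $X$ violates the bound of Theorem \ref{purity}.

First let $x(\alpha_i)=1$ for all $i$. Then $G_x$ is split, and we may take $X$ regular, with centralizer of dimension $n$. By \eqref{multformula}, $F(\emptyset,\emptyset)=0$.

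Next let $n=8$, and let $x$ vanish on $\alpha_6$ and $\alpha_7$ and on no other simple root. It is given by the weight $\rho-\omega_6-\omega_7$, whose square length is $372\equiv0\bmod4$. So $G_x$ is split. Let $\tilde\alpha=(2,3,4,6,5,4,3,2)$ be the highest root. The roots
\[
\alpha_1,\dots,\alpha_5,\qquad\alpha_6+\alpha_7+\alpha_8,\qquad\tilde\alpha-\alpha_8
\]
are non-compact, and they form a base of a system of type $E_6+A_1$. The corresponding nilpotent orbit has dimension $222$, so the centralizer has dimension $26$. Now \eqref{multformula} gives the second assertion.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\begin{lemma}\label{signs}
Let $J\subset\Sigma$ be connected or empty, and let $I\subset\Sigma\cap J^\perp$. Then $F(J,I)\ge0$ if $|J|\ne1$, and $F(J,I)\le0$ if $|J|=1$. Moreover $F(\{4\},I)=0$.
\end{lemma}

\begin{proof}
We first choose $x$ on $J$. If $|J|=1$, we take $x\ne0$, so that $q(x,J)=1$. If $|J|\ge2$, we take $x=(\tilde\alpha_J,\cdot)\bmod2$, where $\tilde\alpha_J$ is the highest root of $\Phi_J$. Then $q(x,J)=2h-4$, where $h\ge3$ is the Coxeter number of $\Phi_J$. This is even and positive.

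Put $x(\alpha_i)=0$ for $i\in I$, and $x(\alpha_i)=1$ for the other $i\in\Sigma\cap J^\perp$. Since $n\notin\Sigma$, we can choose the remaining values so that $x\in\X$. The inequalities follow from \eqref{multformula} and $m(x,J)\ge0$.

For $I\subset\Sigma$ and $i\in\Sigma\cap I^\perp$, we now have
\begin{equation}\label{monotone}
0\le F(\emptyset,I\cup\{i\})=F(\emptyset,I)+F(\{i\},I)\le F(\emptyset,I).
\end{equation}
Let $I\subset\Sigma\cap\{4\}^\perp$. Then $I\subset\{1,6\}$ if $n=7$, and $I\subset\{1,6,7\}$ if $n=8$. So $I$ is obtained by adding isolated nodes either to $\emptyset$ or, when $n=8$, to $\{6,7\}$. By Corollary \ref{vanish} and \eqref{monotone}, we have $F(\emptyset,I)=0$. Applying \eqref{monotone} with $i=4$ gives $F(\{4\},I)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{packet}]
By Lemma \ref{signs}, $a_\Delta=F(\Delta,\emptyset)\ge0$. Suppose first that $x$ does not vanish on $\Delta$. By \eqref{Sigma} and \eqref{multformula}, we have $m(x,\Delta)=\pm a_\Delta$, and so $m(x,\Delta)=a_\Delta$. Taking $x=x_0$ as in Proposition \ref{residue}, we see that $a_\Delta\ge1$.

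Now suppose that $x$ vanishes on $\Delta$. Then $A(x,\Delta)=A(x,\emptyset)$. Put $I=\{i\in\Sigma:x(\alpha_i)=0\}$, which contains $\Delta$. We sort the subsets of $I$ which contain the node $4$ according to the connected component $J$ of that node. This gives
\[
m(x,\emptyset)=F(\emptyset,I)=F(\emptyset,I\smallsetminus\{4\})+\sum_{\substack{4\in J\subset I\\ J\text{ connected}}}F(J,I\cap J^\perp).
\]
Every term on the right is non-negative, by Lemma \ref{signs}. The term with $J=\Delta$ is $a_\Delta$. Hence $m(x,\emptyset)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main7} and \ref{main8}]
Let $\alpha_n$ be the only simple root with $x(\alpha_n)=1$. Then $x\in\X$, and $G_x$ is $E_{7,3}$ or $E_{8,4}$. The representation $A(x,\Delta)=A(x,\emptyset)$ is the holomorphic or the quaternionic discrete series. By Theorem \ref{packet} and \cite{Wa}, the representation $A(x,\emptyset)\otimes\Pi_\f$ is cuspidal.

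The highest weight of the minimal $K$-type is $\lambda-\rho$ plus the sum of the positive non-compact roots. This sum is $18\omega_7$ if $n=7$, and $28\omega_8$ if $n=8$. Together with \eqref{lambda}, this gives the stated $K$-types. Indeed, for $n=8$ the pairing of the highest weight with $\tilde\alpha$ is
\[
3(v-9)+2(u-v+27)=2u+v+27 .
\]
For Theorem \ref{main8}(2) we take $x=0$. The $L$-function in Theorem \ref{main7} is computed in Section \ref{Lfun}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scalar}]
For $G=E_{7,3}$, strong approximation gives $G(\A)=G(\Q)G(\R)^0G(\widehat\Z)$. So each lift with $(a,b,c)=(c+8,c+4,c)$ gives a non-zero classical cusp form of weight $2c+17$. The parameter $c_p$ determines $s_p$, so different $\tau$ give linearly independent forms. The eigenvalues of $c_p$ on $56$ have absolute value at most $p^3$, whereas the lifts of \cite{KY16} have eigenvalues of absolute value $p^8$.

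Chenevier and Renard \cite{CR} found a representation $\tau$ with $(2a,2b,2c)=(23,15,7)$. The multiplicity formula which they assume is proved in \cite{Ta}. This $\tau$ gives the form of weight $24$.

We count the $\tau$ for large $c$ as in \cite{CR}. Let $V_c$ be the representation of the compact group $\SO_7$ with infinitesimal character $(c+8,c+4,c)$. The number of automorphic representations of level one of the definite group $\SO_7$ with this archimedean component is the dimension of the invariants of $W(E_7)^+$ in $V_c$. By Weyl's formulas, $\dim V_c$ is a polynomial of degree $6$ in $c$, and each non-trivial element has trace $O(c^5)$. So the number is asymptotic to a positive constant times $c^6$.

Each $\tau$ contributes once to this number. No two of the weights are consecutive, so the other contributions are sums of symplectic cuspidal representations of ranks $4+2$ or $2+2+2$. There are $O(c)$ choices for a summand of rank $2$, and $O(c^3)$ for a summand of rank $4$ by \cite{Ts}. The other contributions therefore number $O(c^4)$.
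\end{proof}

\section{$L$-functions and Arthur parameters of the lifts}\label{Lfun}

Write $[d]$ for the irreducible representation of $\SL_2$ of dimension $d$. Under $\varphi$, the representation $7$ of $G_2$ becomes $[7]$. The representations $26$ and $52$ of $F_4$ become $[9]+[17]$ and $[3]+[11]+[15]+[23]$. For $n=7$, the rule \eqref{branch} gives
\[
L(s,\Pi)=\frac{L(s,\tau,\wedge^3)}{L(s,\tau)}\prod_{|i|\le3}L(s+i,\tau),
\]
which is the formula of Theorem \ref{main7}. For $n=8$, the $L$-function of degree $248$ is
\[
L(s,\Pi)=\frac{L(s,\tau,\wedge^2)}{L(s,\tau)}\prod_{d\in\{4,8\}}\ \prod_{|i|\le d}L(s+i,\tau)\prod_{d\in\{1,5,7,11\}}\ \prod_{|i|\le d}\zeta(s+i).
\]

\begin{remark}
In terms of the hypothetical Langlands group $\mathcal L$, the parameter of the lift is
\[
\mathcal L\times\SL_2(\C)\xrightarrow{\ \tau\times\varphi\ }H\times C\longrightarrow\widehat G .
\]
Its centralizer is the center of $\widehat G$. Arthur's conjecture therefore predicts that every member of the packet is automorphic, with multiplicity one. Theorem \ref{packet} gives the lower bound in level one. The upper bound remains open.
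\end{remark}

\begin{thebibliography}{99}

\bibitem{AJ} J. Adams and J. Johnson, \emph{Endoscopic groups and packets of non-tempered representations}, Compositio Math. 64 (1987).

\bibitem{Ar89} J. Arthur, \emph{Unipotent automorphic representations: conjectures}, Ast\'erisque 171--172 (1989).

\bibitem{Ar03} J. Arthur, \emph{A stable trace formula III}, Ann. of Math. 158 (2003).

\bibitem{Ar13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloquium Publ. 61, 2013.

\bibitem{At} H. Atobe, \emph{Applications of Arthur's multiplicity formula to Siegel modular forms}, preprint, 2018.

\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, preprint, 2024.

\bibitem{Ba} W. L. Baily, \emph{An exceptional arithmetic group and its Eisenstein series}, Ann. of Math. 91 (1970).

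\bibitem{BM} D. Barbasch and A. Moy, \emph{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. 6 (1993).

\bibitem{BV} D. Barbasch and D. Vogan, \emph{The local structure of characters}, J. Funct. Anal. 37 (1980).

\bibitem{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).

\bibitem{BS} M. Burger and P. Sarnak, \emph{Ramanujan duals II}, Invent. Math. 106 (1991).

\bibitem{CFK} Y. Cai, S. Friedberg and E. Kaplan, \emph{Doubling constructions: global functoriality for non-generic cuspidal representations}, Invent. Math. 238 (2024); arXiv:1802.02637.

\bibitem{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem{CL} P.-H. Chaudouard and G. Laumon, \emph{Le lemme fondamental pond\'er\'e II}, Ann. of Math. 176 (2012).

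\bibitem{Ch} G. Chenevier, \emph{Subgroups of $\Spin(7)$ or $\SO(7)$ with each element conjugate to some element of $G_2$ and applications to automorphic forms}, Doc. Math. 24 (2019).

\bibitem{CR} G. Chenevier and D. Renard, \emph{Level one algebraic cusp forms of classical groups of small rank}, Mem. Amer. Math. Soc. 237 (2015).

\bibitem{Cl} L. Clozel, \emph{Spectral theory of automorphic forms}, in Automorphic forms and applications, IAS/Park City Math. Ser. 12, 2007.

\bibitem{Da} R. Dalal, \emph{Counting discrete, level-$1$, quaternionic automorphic representations on $G_2$}, J. Inst. Math. Jussieu.

\bibitem{Gr} B. H. Gross, \emph{Groups over $\Z$}, Invent. Math. 124 (1996).

\bibitem{Ha} T. Hales, \emph{On the fundamental lemma for standard endoscopy: reduction to unit elements}, Canad. J. Math. 47 (1995).

\bibitem{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

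\bibitem{HLTT} M. Harris, K.-W. Lan, R. Taylor and J. Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).

\bibitem{Ik94} T. Ikeda, \emph{On the theory of Jacobi forms and Fourier--Jacobi coefficients of Eisenstein series}, J. Math. Kyoto Univ. 34 (1994).

\bibitem{Ik01} T. Ikeda, \emph{On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$}, Ann. of Math. 154 (2001).

\bibitem{IY} T. Ikeda and S. Yamana, \emph{On the lifting of Hilbert cusp forms to Hilbert--Siegel cusp forms}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

\bibitem{KY16} H. H. Kim and T. Yamauchi, \emph{Cusp forms on the exceptional group of type $E_7$}, Compos. Math. 152 (2016).

\bibitem{KY26} H. H. Kim and T. Yamauchi, \emph{On explicit Fourier expansions of theta lifts to $\SO(3,n+1)$ arising from elliptic newforms of level one}, arXiv:2606.05549.

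\bibitem{Ko} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).

\bibitem{Li} J.-S. Li, \emph{Some results on the unramified principal series of $p$-adic groups}, Math. Ann. 292 (1992).

\bibitem{MW95} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem{MW16} C. M\oe glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316--317, 2016.

\bibitem{PT} S. Patrikis and R. Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. 151 (2015).

\bibitem{Po20} A. Pollack, \emph{The Fourier expansion of modular forms on quaternionic exceptional groups}, Duke Math. J. 169 (2020).

\bibitem{Po24} A. Pollack, \emph{Automatic convergence and arithmeticity of modular forms on exceptional groups}, arXiv:2408.09519.

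\bibitem{SR} S. Salamanca-Riba, \emph{On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case}, Duke Math. J. 96 (1999).

\bibitem{Sh} D. Shelstad, \emph{Characters and inner forms of a quasi-split group over $\R$}, Compositio Math. 39 (1979).

\bibitem{Ta} O. Ta\"ibi, \emph{Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. 21 (2019).

\bibitem{Ts} R. Tsushima, \emph{An explicit dimension formula for the spaces of generalized automorphic forms with respect to $\Sp(2,\Z)$}, Proc. Japan Acad. Ser. A 59 (1983).

\bibitem{Vo} D. Vogan, \emph{Gelfand--Kirillov dimension for Harish-Chandra modules}, Invent. Math. 48 (1978).

\bibitem{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).

\bibitem{Wa} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, in Operator algebras and group representations II, Pitman, 1984.

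\bibitem{Ya} H. Yamashita, \emph{Associated varieties and Gelfand--Kirillov dimensions for the discrete series of a semisimple Lie group}, Proc. Japan Acad. Ser. A 70 (1994).

\end{thebibliography}

\end{document}
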